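\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}

\theoremstyle{definition}
\newtheorem*{defn}{Definition}

\def\co{\colon\thinspace}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathcal C}
\newcommand{\FF}{\mathcal F}
\newcommand{\LL}{\mathcal L}
\newcommand{\VV}{\mathcal V}
\newcommand{\DB}{\bar{\partial}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\ra}{\rightarrow}

\begin{document}

\title{Taut Symplectic Foliations of Spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that every odd-dimensional sphere of dimension at least five carries
a foliation of codimension one and an exact $2$-form that is symplectic on
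each leaf. The same holds for every simply connected, Stein fillable manifold
in these dimensions. Thus Novikov's theorem on the $3$-sphere, which can be
proved by filling with holomorphic discs, has no analogue for strong
symplectic foliations.
\end{abstract}

\maketitle

\section{Introduction}

A foliation of codimension one is called {\em symplectic\/} if its leaves
carry a smoothly varying family of symplectic forms. This is the same thing as
a regular Poisson structure of corank one. The foliation is {\em strong}, or
$2$-calibrated, if the family is the restriction of a closed $2$-form. In
dimension three every oriented foliation is symplectic, and the strong ones are
precisely the taut ones. The Reeb foliation of $S^3$ is therefore symplectic,
while by Novikov's theorem~\cite{novi65} no foliation of $S^3$ is strong.

The latter fact is a close relative of Cerf's theorem $\Gamma_4=0$. Eliashberg's
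proof of $\Gamma_4=0$, carried out in detail by Geiges--Zehmisch~\cite{geze10},
has two ingredients: the uniqueness of the tight contact structure
on~$S^3$~\cite{elia92}, and the method of filling with holomorphic
discs~\cite{elia90}. These also rule out taut foliations. Such a foliation makes
$S^3\times[-1,1]$ a symplectic manifold with Levi-flat boundary. By
Eliashberg--Thurston~\cite{elth98} the boundary can be perturbed to a weakly
convex one. The contact structures obtained are tight, hence standard, and
the filling with discs then forces the boundary to be connected.

How much of this persists in higher dimensions? All odd-dimensional spheres can
be foliated, by the work of Lawson~\cite{laws71}, Durfee~\cite{durf72} and
Tamura. Mitsumatsu~\cite{mits18} proved that Lawson's foliation of $S^5$ is
symplectic; it has a compact leaf, so it is not strong. Strong symplectic
foliations are accessible to Donaldson's methods~\cite{ibma04,mart13,mpp18} and
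to holomorphic discs~\cite{gnt}, and they are the usual candidates for a
generalisation of taut foliations. Venugopalan~\cite{venu} showed that the
statements about fundamental groups in Novikov's theorem can fail for them.
As far as we know, two basic questions have remained open. Does any sphere of
dimension at least seven carry a symplectic foliation of codimension one? Does
any closed, simply connected manifold carry a strong one? We answer both.

\begin{thm}
\label{thm:main}
Let $M$ be a closed, simply connected manifold of dimension $2n+1\geq 5$.
Suppose that $M$ bounds a compact almost complex manifold made of handles of
index at most $n+1$. Then $M$ carries a smooth foliation of codimension one and a
$1$-form $\beta$ such that $d\beta$ is symplectic on every leaf.
\end{thm}

The hypothesis holds whenever $M$ bounds a Stein domain.

\begin{cor}
\label{cor:main}
The following manifolds carry strong symplectic foliations:
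\begin{itemize}
\item[(1)] the spheres $S^{2n+1}$ for all $n\geq 2$;
\item[(2)] all closed, simply connected almost contact $5$-manifolds;
\item[(3)] all closed, simply connected almost contact $7$-manifolds with
torsion-free~$\pi_2$.
\end{itemize}
\end{cor}

A cooriented symplectic foliation defines an almost contact structure, so (2)
settles the existence question for simply connected $5$-manifolds. If the
foliation in the theorem is $\ker\alpha$, then $d(\beta+t\alpha)$ is an exact
symplectic form on $M\times[-1,1]$ with Levi-flat boundary. For $M=S^3$ this is
the object that holomorphic discs exclude. We do not claim that the boundary can be
made convex, nor do we prescribe the homotopy class of the foliation.

The proof starts from flexibility theorems of Meigniez~\cite{meig17},
Borman--Eliashberg--Murphy~\cite{bem15}, Eliashberg--Murphy~\cite{elmu23} and
Bertelson--Meigniez~\cite{beme}. These yield leafwise symplectic forms in the
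presence of boundary, or forms that are only conformally symplectic. Our task
is to remove the boundary and then to recover the prescribed manifold.

Section~\ref{section:idea} explains the strategy and fixes the terminology. In
Section~\ref{section:proof} we derive the theorem from two propositions. The
first of these is proved in Sections \ref{section:concave}
to~\ref{section:boundary}, and the second in Sections \ref{section:Milnor}
and~\ref{section:links}.

All foliations are smooth, cooriented, transverse to the boundary, and of codimension
one unless stated otherwise. A foliation is {\em minimal\/} if all its leaves are dense.
Closed transversals are positively oriented. We write
$\lambda_0=\frac12\sum(x_j\,dy_j-y_j\,dx_j)$.

\section{Idea of the proof}
\label{section:idea}

We begin four dimensions above $M$, with a leafwise exact symplectic foliation that
has both convex and concave boundary. A convex end cannot be capped off leaf by
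leaf, by Stokes's theorem. It can, however, be split into many small ends, which are
fed back into the foliation along a closed transversal. This idea is modelled on
Hirsch's foliation~\cite{hirs75}. Only concave boundary then remains.

Near a concave boundary the prequantum line bundle has a holomorphic section
without zeros that grows exponentially. Adding it to a Donaldson section gives a
zero set that misses the boundary. This is a closed manifold $X$ of dimension
$2n+3$ with a strong symplectic foliation.

A second Donaldson section cuts out a submanifold $Z\subset X$ from which $M$ can be
obtained by surgery on $n$-spheres. We show that each small region in a leaf of $Z$ lies in
a Milnor fibre inside that leaf. These Milnor fibres contain enough Lagrangian
spheres to perform the surgery by Dehn twists.

\subsection{Liouville foliations}

\begin{defn}
A {\bf Liouville foliation} on a compact manifold is a foliation $\FF$ with a
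$1$-form $\beta$ such that $d\beta$ is non-degenerate on the leaves and the
leafwise Liouville vector field is transverse to the boundary. A boundary
component is {\bf convex} or {\bf concave} according as this vector field points
outwards or inwards.
\end{defn}

Any leafwise form extends to a global one, so in constructions we only specify
$\beta$ along the leaves. A boundary component $\Gamma\times S^1$, foliated by the
$\Gamma\times\{\theta\}$, is a {\bf product end} if the leafwise form does not depend
on~$\theta$. It is a {\bf standard end} of radius $r$ if $\Gamma$ is the sphere of radius
$r$ in $(\C^m,\lambda_0)$.

A convex end can be glued to a concave end with the same leafwise contact structures,
provided that the contact forms on the convex end are smaller: one inserts a piece of the
symplectisation. By the parametric Darboux theorem, after adding a leafwise exact form
to $\beta$, a closed transversal has a neighbourhood $B^{2m}(r)\times S^1$ on which
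$\beta=\lambda_0$. Removing it creates a concave standard end.

\subsection{Dehn twists}
\label{subsection:Dehn}
Let $Z$ be a closed manifold of dimension $2n+1\geq5$ with a Liouville foliation, and let
$L$ be a parametrised Lagrangian sphere in a leaf. By Reeb stability and Moser's argument,
$L$ has a neighbourhood $D^*S^n\times(-\varepsilon,\varepsilon)$ on which we may take
$\beta$ to be the canonical form $\lambda$. Cut along $D^*S^n\times\{0\}$ and reglue
by a Dehn twist $\tau^{\pm1}$, cf.~\cite{mart13}. We have $(\tau^{\pm1})^*\lambda=\lambda+dh$
with $h$ compactly supported. Adding a transversely cut-off multiple of $dh$ on one
side of the cut makes the result a Liouville foliation again.

The new manifold is obtained by surgery on $L$ with one of the two {\bf Dehn framings}.
These identify the normal space $T_xS^n\oplus\R$ with $\R^{n+1}$ by $(v,t)\mapsto v\pm tx$.
Up to a constant reflection they differ by the characteristic map of $TS^{n+1}$, which
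generates the kernel of $\pi_n(\SO(n+1))\ra\pi_n(\SO)$. This kernel is infinite cyclic for
$n$ odd, and of order at most two for $n$ even.

\subsection{Framed classes}
For a simply connected open set $N\subset Z$, let $\Pi(N)$ be the $n$-th homotopy group of
the stable oriented frame bundle of~$N$. A normally framed $n$-sphere in $N$ has a
{\bf framed class} in $\Pi(N)$, given by the stable trivialisation of $TZ$ that extends over
the surgery handle. The two Dehn framings of $L$ have the same class~$[L]$.

If $a$ is a second Lagrangian sphere in the same leaf, and $N$ contains $L$ and the support of
$\tau_a$, then the Picard--Lefschetz formula holds in the form
\begin{equation}
\label{eqn:PL}
[\tau_aL]=[L]\pm(L\cdot a)[a]\in\Pi(N).
\end{equation}
Indeed, in the model $\{\sum z_j^2=1\}\subset\C^{n+1}$ the class $[a]$ is given by the stable
framing induced from $\C^{n+1}$. Being the monodromy of $\sum z_j^2$, the twist preserves this
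framing up to compactly supported homotopy. So each intersection point contributes~$\pm[a]$.

When $Z$ is simply connected and is the transverse zero set of a function $X\ra\C$, we have
$TZ\oplus\R^2=TX|_Z$. A null-homotopy in $X$ of a sphere in $Z$ then determines a framed class.
This defines a homomorphism
\[ \partial\co\pi_{n+1}(X,Z)\longrightarrow\Pi(Z).\]

\section{From the surgery to the foliation}
\label{section:proof}

Fix $n\geq2$. The two main steps are the following.

\begin{prop}
\label{prop:ambient}
Let $W$ be a compact, simply connected almost complex manifold of dimension $2n+2$, made of
handles of index at most $n+1$. Then there are a closed $(2n+3)$-manifold $X$ with a minimal
Liouville foliation and a map $f\co W\ra X$ such that $f$ induces isomorphisms on $\pi_j$ for
$j\leq n$, and $f^*TX$ is stably isomorphic to~$TW$.
\end{prop}

\begin{prop}
\label{prop:surgery}
Let $X$ be a closed, simply connected $(2n+3)$-manifold with a minimal Liouville foliation.
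Then there is a function $s\co X\ra\C$, leafwise transverse to zero, whose zero set $Z$ has these
properties:
\begin{itemize}
\item[(1)] The foliation and the form $\beta$ restrict to a Liouville foliation on~$Z$.
\item[(2)] The pair $(X,Z)$ is $n$-connected.
\item[(3)] Every framed link of $n$-spheres in $Z$ whose framed classes lie in the image of
$\partial$ is isotopic to a link of Lagrangian spheres in leaves, each with a Dehn framing.
\end{itemize}
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $W$ be the given handlebody. The pair $(W,M)$ is $n$-connected, so $W$ is simply connected.
Take $X$ and $Z$ from the propositions. Both $M\ra X$ and $Z\ra X$ are $n$-connected maps covered
by stable isomorphisms of tangent bundles. Both bound as such: $M$ bounds $W$, and $Z$ bounds
the preimage under $s$ of a generic ray. Hence there is a cobordism $C$ from $Z$ to $M$ with a
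map $C\ra X$ of the same kind.

By surgery in the interior of $C$ we make this map $(n+1)$-connected
\cite[Proposition~4]{krec99}. Then $C$ is simply connected, and $(C,Z)$ and $(C,M)$ are
$n$-connected. By duality, $H_*(C,Z)$ is free and concentrated in degree $n+1$. Since
$\dim C\geq6$, Smale's theorem~\cite{smal62} shows that $C$ is obtained from $Z\times[0,1]$ by
attaching handles of index $n+1$ only.

The core of each handle defines an element of $\pi_{n+1}(X,Z)$, whose image under $\partial$ is the
framed class of the attaching sphere. By (3) we may take the attaching spheres to be
Lagrangian, with Dehn framings. The surgeries of Section~\ref{subsection:Dehn} now produce a
Liouville foliation on~$M$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
For (1) take the ball. The manifolds in (3) are Stein fillable by~\cite{bcs14}.

In (2), suppose first that $M$ is spin. Since $\Omega_5^{\mathrm{Spin}}=0$, it bounds a spin manifold $W$,
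which we make $2$-connected by surgery. Otherwise choose a $\mathrm{Spin}^c$-structure for which
$c_1\co\pi_2(M)\ra\Z$ is onto. Since $\Omega_5^{\mathrm{Spin}^c}=0$, we find a simply connected
$\mathrm{Spin}^c$ null-bordism $W$ with $c_1\co\pi_2(W)\ra\Z$ an isomorphism. In either case $(W,M)$ is
$2$-connected, so $W$ is made of handles of index at most~$3$ by~\cite{smal62}. On such a manifold a
$\mathrm{Spin}^c$-structure lifts to an almost complex structure.
\end{proof}

\section{Foliations with concave boundary}
\label{section:concave}

In this section leaves have dimension $2m$, where $m\geq4$. We use the following results.

\begin{itemize}
\item[(M)] On a closed, connected manifold of dimension at least four, every cooriented hyperplane
field is homotopic to a minimal foliation~\cite{meig17}.
\item[(BM)] Let $A$ be a compact foliated $(2m+1)$-manifold with $\partial A=\partial_-A\sqcup\partial_+A$.
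Suppose that every leaf meets $\partial_-A$, $\partial_+A$ and a closed transversal. Then every leafwise
non-degenerate $2$-form is homotopic, through such forms, to $d\beta$ for a Liouville foliation that is
concave along $\partial_-A$ and convex along~$\partial_+A$. This is \cite[Theorem~B]{beme} with
vanishing Lee form.
\item[(BEM)] On a closed, connected manifold, the contact structures with a given overtwisted disc
form a space weakly homotopy equivalent, by inclusion, to the corresponding space of almost contact
structures~\cite{bem15}.
\item[(EM)] A connected almost symplectic cobordism of dimension at least six between non-empty contact
manifolds is homotopic, relative to the boundary, to a Liouville cobordism, provided that one concave
boundary component is overtwisted \cite[Theorem~1.1]{elmu23}.
\end{itemize}

The only obstruction to destabilising a stable complex structure on a cobordism, relative to the
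boundary, lies in the top degree. So by (BEM) and (EM), a connected stably complex cobordism between
non-empty contact manifolds becomes a Liouville cobordism after we remove a ball. The boundary of the
ball is an additional concave end.

\begin{lem}
\label{lem:transversal}
In a minimal foliation of a compact, connected manifold with fundamental group $0$ or $\Z$, every
loop is freely homotopic to a closed transversal.
\end{lem}

\begin{proof}
Recall that a loop made of leafwise arcs and at least one positively transverse arc, and of no
other arcs, is homotopic to a closed transversal. By minimality there is a closed transversal $\gamma$,
it meets every leaf infinitely often, and the set $P\subset\pi_1$ of classes of closed transversals is
closed under addition.

Cut $\gamma$ at $l$ points of one leaf and close up the arcs inside that leaf. This writes $[\gamma]$ as a
sum of $l$ elements of~$P$. For $l>|[\gamma]|$ these are neither all positive nor all negative. Hence
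$0\in P$.

Let $\gamma_0$ be a null-homotopic closed transversal. Any loop is homotopic to one made of leafwise arcs
and short transverse arcs. Each negatively transverse arc can be slid along the leaves onto $\gamma_0$ and
replaced by the complementary arc of~$\gamma_0$.
\end{proof}

A {\bf tube cobordism} is a Liouville foliation by the fibres of a bundle over $S^1$ whose fibre is
$S^{2m}$ with finitely many open balls removed. The {\bf degree} of a boundary component is the number of
spheres in which it meets a fibre.

\begin{lem}
\label{lem:ends}
Let $\xi_\theta$ be a loop of contact structures on $S^{2m-1}$ that is induced by a loop of almost complex
structures on~$D^{2m}$. Then there are two tube cobordisms, with all boundary components of degree one, as follows.
\begin{itemize}
\item[(1)] The convex boundary is the loop $\xi_\theta$, and the concave boundary is a product end.
\item[(2)] The convex boundary is a standard end, and the concave boundary consists of the loop
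$\xi_\theta$ and a product end.
\end{itemize}
\end{lem}

\begin{proof}
After applying a loop of diffeomorphisms homotopic to a loop of rotations, we may assume that $\xi_\theta$ is
constant and standard on a ball. Let $\zeta$ be the overtwisted structure in the homotopy class of the
standard structure~$\xi_{\st}$. The loop $\xi_\theta\#\zeta$ has a fixed overtwisted disc.

Regard almost contact structures as maps $S^{2m-1}\ra\SO(2m)/\U(m)$. Our loop is homotopic to a loop of
constant maps, so it is contractible. The constant maps form a section of the evaluation at a point, so the
loop is also contractible relative to a ball around the overtwisted disc. By (BEM) it is homotopic to a constant
loop through loops of contact structures. A homotopy $\alpha_{\theta,t}$ of contact forms gives the leafwise Liouville
form $e^{Kt}\alpha_{\theta,t}$ for $K$ large. We thus have tube cobordisms in both directions between
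$\xi_\theta\#\zeta$ and the constant loop~$\zeta$. By (EM) there is also a Liouville cobordism
$E\cong S^{2m-1}\times[0,1]$ from $\zeta$ to~$\xi_{\st}$.

For (2), join $\xi_\theta$ to $\zeta$ by a Weinstein $1$-handle, pass to the constant loop, and continue with
$E\times S^1$.

For (1), note that the Liouville flow expands volume. So almost every trajectory from the concave end of $E$ reaches the
convex end. A neighbourhood of such a trajectory in the completion of $E$ is the symplectisation of a Darboux ball.
Form the connected sum of $E$ with the symplectisation of $\xi_\theta$ along these neighbourhoods, cf.~\cite{cmp19}.
It leads from $\xi_\theta\#\zeta$ to $\xi_\theta\#\xi_{\st}\cong\xi_\theta$. Precede it by the cobordism from the
constant loop.
\end{proof}

The next lemma allows us to shrink a convex end, at the cost of making its transversal longer.

\begin{lem}
\label{lem:shrink}
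For any $R,r>0$ there is a tube cobordism whose convex boundary is one standard end of radius $r$, and whose concave
boundary consists of a standard end of radius $R$ and degree one, and further product ends.
\end{lem}

\begin{proof}
Let $T=\R^m/\Z^m$. The complement of a neighbourhood of the Clifford torus in a large ball is a stably complex
cobordism from $S^*T$ to the standard sphere. The complement of a ball in $D^*T$ is one in the opposite direction. Turn
both upside down, and make them Liouville by removing a ball. After scaling and adding collars, we have a cobordism
$E_1$ from the sphere of radius $R$ to $\{|p|=r_1\}\subset T^*T$, and a cobordism $E_2$ from $\{|p|=r_2\}$ to the sphere of
radius~$r$. Each has one more concave end. Smoothly, $E_2$ is $T\times D^m$ with two balls removed.

Choose an integer $K$ with $(K-1)r_2>r_1$. Define $B\co\Z^m\ra\Z^m$ by $Be_j=Ke_j+e_{j+1}$, where $e_{m+1}=0$. Its cokernel
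is cyclic of order $K^m$. Let $\widetilde E_2$ be the corresponding cyclic cover of $E_2$, and $\psi$ a generator of the deck
group. The substitution $q=Bq'$, $p'=B^tp$ identifies the cover of $\{|p|=r_2\}$, with its form $p\,dq$, with a
hypersurface in $T^*T$ on which $|p'|\geq(K-1)r_2>r_1$.

On this hypersurface $\psi$ is a translation of~$T$. Translations preserve $p'\,dq'$ and are isotopic to the identity
through translations. So this boundary component of the mapping torus of $\psi$ is a product end, to which we can glue the convex
end of $E_1\times S^1$. The $K^m$ convex spheres of $\widetilde E_2$ are permuted cyclically by $\psi$, so they form one standard end of
radius~$r$. Likewise the additional concave spheres form one product end. The substitution extends over $T\times\R^m$, so
the fibre $E_1\cup\widetilde E_2$ is a sphere with balls removed.
\end{proof}

\begin{prop}
\label{prop:concave}
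Let $X_0$ be a closed, simply connected almost contact manifold of dimension $2m+1$. There is a compact manifold
$\widehat X$ with a minimal Liouville foliation whose boundary consists of concave product ends, with the following
property. It contains the complement $A_0$ of tubular neighbourhoods of two circles in $X_0$, and the inclusion
$A_0\ra\widehat X$ induces isomorphisms on $\pi_j$ for $j\leq2m-2$.
\end{prop}

\begin{proof}
Let $\Sigma$ be a closed, connected almost contact $(2m+1)$-manifold. By (M) it has a minimal foliation with a leafwise non-degenerate
$2$-form. Remove tubular neighbourhoods of two closed transversals $\gamma$ and $\gamma'$, and apply (BM) with the convex end
at~$\gamma$. Both boundary loops satisfy the hypothesis of Lemma~\ref{lem:ends}. Attach the two cobordisms from that lemma,
suitably scaled. We obtain a Liouville foliation $A(\Sigma,\gamma)$ with one convex end, which is standard, and with concave product
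ends. It is minimal. Indeed, removing balls from the leaves keeps them connected, and every fibre of a tube cobordism is
attached to one of these leaves. The same remark applies to all the gluings below.

Take $\Sigma=S^1\times S^{2m}$. By Lemma~\ref{lem:transversal} we can choose $\gamma$ null-homotopic, and we find a closed
transversal $\delta$ in $A(\Sigma,\gamma)$ that generates~$\pi_1$. Let $R$ be the radius of the convex end. Remove a standard
neighbourhood of $\delta$, of radius $r$ say. Join the two standard ends by the cobordism of Lemma~\ref{lem:shrink}, and call the
result~$X_1$. Its boundary consists of concave product ends.

Each tube cobordism, and each of its boundary components, has a $(2m-1)$-connected map to a circle. So does $\Sigma$ with
neighbourhoods of circles removed. Hence $X_1$ has a $(2m-1)$-connected map to the following complex. Take circles $x$ and $y$,
representing $\Sigma$ and the cobordism of Lemma~\ref{lem:shrink}. Join them by two annuli, one from a constant loop to $y$, and
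one from a power of $y$ to~$x$. The first annulus makes $y$ the boundary of a disc. The second then contributes a new
loop, together with a $2$-cell that cancels~$x$. So this complex is homotopy equivalent to a circle.

By Lemma~\ref{lem:transversal}, the generator of $\pi_1(X_1)\cong\Z$ is a closed transversal. Remove a standard neighbourhood
of it, and glue in $A(X_0,\gamma_0)$, for some closed transversal $\gamma_0$, after scaling down its form. This is~$\widehat X$. As
before, it has a $(2m-1)$-connected map to the union of $X_0$ with a circle identified with $\gamma_0$, that is, to~$X_0$. On $A_0$ this
map is the inclusion, which is $(2m-1)$-connected as well.
\end{proof}

\section{Transversality}
\label{section:transversality}

We need a version of Donaldson's theorem~\cite{dona96} for foliations and along hypersurfaces. Such versions are due to
Ibort--Mart\'{\i}nez Torres~\cite{ibma04} and Mohsen~\cite{mohs19}. To have exactly the statement we use, we include a short proof.
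As in~\cite{auro02}, transversality is obtained by keeping a $1$-jet away from zero.

Let $(X,\FF,\beta)$ be a compact Liouville foliation with leaves of dimension $2m$. We also allow $X$ to be a single leaf. Choose a
leafwise almost complex structure $J$ compatible with $d\beta$, and a metric $g$ equal to $d\beta(\,\cdot\,,J\,\cdot\,)$ on the leaves.
On complex-valued functions consider the connection $\nabla=d-ik\beta$. Write $\partial$ and $\DB$ for the complex linear and antilinear parts of
its restriction to the leaves.

From now on norms and distances refer to the metric~$kg$. The integer $k$ is large, and constants $C,c>0$ are independent of~$k$.
A sequence of functions $s=s_k$ is {\bf asymptotically holomorphic} if
\[ \|s\|:=|s|+|\nabla s|+|\nabla^2s|+\sqrt k\,\bigl(|\DB s|+|\nabla\DB s|\bigr)\leq C .\]

\begin{prop}
\label{prop:transverse}
Let $N\subset X$ be a compact submanifold and $H\subset T\FF|_N$ a complex subbundle of rank $h$, where $\dim N\leq2h+1$. Let $s^0$ be
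asymptotically holomorphic and $\delta>0$. Then there are $\eta>0$ and, for all large $k$, functions $s$ with
\[ \|s-s^0\|\leq\delta\;\text{ on }X,\qquad |s|+\bigl|\partial s|_H\bigr|\geq\eta\;\text{ on }N.\]
\end{prop}

\begin{proof}
Extend all data slightly beyond~$\partial X$. Around each $p\in X$ take a chart $(z,\theta)$, with uniform bounds, in which the leaves are
the level sets of $\theta$, the structure $J$ is standard at $p$, and
\[ \beta=\lambda_0+d\phi+b\,d\theta\quad\text{with}\quad b(0,\theta)=0.\]
With a fixed cut-off function $\chi$, set
\[ \sigma_{p,0}=\chi\,e^{ik\phi}e^{-k(|z|^2+\theta^2)/4},\qquad\sigma_{p,j}=\sqrt k\,z_j\,\sigma_{p,0},\quad j=1,\ldots,m.\]
These are the usual peak sections. They satisfy $\|\sigma_{p,j}\|(x)\leq Ce^{-c\,d(p,x)^2}$. For $d(p,x)\leq1$ the jets
$(\sigma_{p,j},\partial\sigma_{p,j})(x)$ form a basis of $\C\oplus\mathrm{Hom}_{\C}(T_x\FF,\C)$, with uniform bounds.

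Let $P$ be a maximal $1$-separated subset of~$X$. A ball of radius $D\geq1$ contains at most $CD^{2m+1}$ points of~$P$. Put
\[ s=s^0+\sum_{p\in P}\sum_jw_{p,j}\,\sigma_{p,j},\]
where the $w_{p,j}$ are independent random variables, uniformly distributed in a disc about $0\in\C$. We take this disc so small,
independently of $k$, that always $\|s-s^0\|\leq\delta$. Constants may now depend on~$\delta$.

Let $s^p$ be the function obtained by keeping only the terms of the sum centred within distance $D$ of~$p$. On the unit ball $B_p$ about $p$
we have $\|s-s^p\|\leq Ce^{-cD^2}$. Let $A_p$ be the event that
\[ t_p:=|s^p|+\bigl|\partial s^p|_H\bigr|\leq2\eta\quad\text{somewhere on }N\cap B_p .\]

The function $t_p$ is $C$-Lipschitz. Cover $N\cap B_p$ by $C\eta^{-\dim N}$ balls of radius $\eta$ with centres in $N\cap B_p$. If $A_p$ occurs, then
$t_p\leq C\eta$ at one of the centres. At a given centre this has probability at most $C\eta^{2h+2}$, as one sees by fixing all variables other
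than $w_{p,0},\ldots,w_{p,m}$. So $A_p$ has probability at most~$C\eta$.

The event $A_p$ is independent of the collection of all $A_q$ with $d(p,q)>2D$, which omits at most $CD^{2m+1}$ events. Set $\eta=D^{-2m-2}$ and choose $D$
large, independently of~$k$. Then the probability bound times the number of omitted events is less than $1/e$. By the Lov\'asz local lemma
\cite[Chapter~5]{alsp} there is a choice of coefficients for which no $A_p$ occurs. For $D$ large the truncation error is less than $\eta$, and the proposition follows.
\end{proof}

Suppose that $|u|+|\partial u|\geq\eta$ and $|\DB u|\leq Ck^{-1/2}$ everywhere. Then $u$ is leafwise transverse to zero, and the leafwise tangent spaces of
$u^{-1}(0)$ are $O(k^{-1/2})$-close to complex subspaces. They are therefore symplectic for $k$ large.

\section{Removing the boundary}
\label{section:boundary}

\begin{prop}
\label{prop:closed}
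Let $\widehat X$ be a compact $(2m+1)$-manifold, $m\geq2$, with a minimal Liouville foliation whose boundary consists of concave product ends. Then there
is a closed submanifold $X$ in its interior, of codimension two and with trivial normal bundle, on which the foliation restricts to a minimal Liouville
foliation. Moreover, the pair $(\widehat X,X)$ is $(m-1)$-connected.
\end{prop}

\begin{proof}
After adding pieces of symplectisations, $\partial\widehat X$ has a collar $[1,4]\times\Gamma\times S^1$ on which $\beta=\varphi\alpha$. Here
$\varphi\in[1,4]$, the boundary is $\{\varphi=1\}$, and $\alpha$ is a contact form on the possibly disconnected manifold~$\Gamma$. On the collar choose $J$ and $g$ independent of
$\theta\in S^1$, such that $J$ preserves $\xi=\ker\alpha$ and sends $\varphi\partial_\varphi$ to the Reeb field. Then $\vartheta=d\varphi+i\beta$ is complex
linear on the leaves and vanishes on~$\xi$. Set
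\[ a=\chi(\varphi)\,e^{-k(\varphi-2)},\]
where $\chi=1$ on $[1,3]$ and $\chi=0$ near~$4$, and extend $a$ by zero. For $\varphi\leq3$ we have
\[ \nabla a=-ka\vartheta,\qquad\DB a=0 .\]
Elsewhere $a$ and its derivatives are exponentially small. Note that $|k\vartheta|$ is of the order~$\sqrt k$.

\vspace{1mm}

(i) {\em The section.} Apply Proposition~\ref{prop:transverse} to the single leaf $[1,4]\times\Gamma$, with $N=\{2\}\times\Gamma$ and $H=\xi$. Cut off the
result by a function of $\varphi$, and regard it as a function on $\widehat X$ that is independent of~$\theta$. Then apply the proposition again, with $N=\widehat X$,
$H=T\FF$ and $\delta$ small. We obtain an asymptotically holomorphic $s$ and $\eta>0$ with
\[ |s|+|\partial s|\geq\eta\;\text{ on }\widehat X,\qquad|s|+\bigl|\partial s|_\xi\bigr|\geq\eta\;\text{ on }\{\varphi=2\}.\]
Put $u=s+a$. Then $|\DB u|+|\nabla\DB u|\leq Ck^{-1/2}$. We claim that
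\begin{equation}
\label{eqn:u}
|u|+|\partial u|\geq\eta/8\quad\text{on }\widehat X .
\end{equation}

Outside the collar, and for $\varphi\geq2+k^{-3/4}$, both $a$ and $\nabla a$ tend to zero, so the claim holds there. Consider any other point with $|u|\leq\eta/8$.
There $a\leq C$, so $\varphi\geq2-C/k$. The point is therefore at distance $O(k^{-1/4})$ from $\{\varphi=2\}$, and
$|s|+|\partial s|_\xi|\geq\eta/2$. If $a\geq\eta/8$, then $\partial u=\partial s-ka\vartheta$ has norm at least $c\sqrt k$. If $a\leq\eta/8$, then
$|s|\leq\eta/4$, so $\partial u|_\xi=\partial s|_\xi$ has norm at least $\eta/4$. This proves~\eqref{eqn:u}.

Near the boundary $a$ is exponentially large. So $X:=u^{-1}(0)$ is a closed submanifold of the interior, and it inherits a Liouville foliation.

\vspace{1mm}

(ii) {\em Connectivity.} This is the usual Lefschetz argument, applied to $\rho=|u|^2$. The leafwise gradient of $\rho$ points outwards along $\partial\widehat X$.
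At a leafwise critical point with $u\neq0$, the equations $d\rho(v)=d\rho(Jv)=0$ give $|\partial u|=|\DB u|\leq Ck^{-1/2}$. Hence $|u|\geq\eta/16$
by~\eqref{eqn:u}. For a leafwise unit vector $v$, the curvature of $\nabla$ is $-i$ on $(v,Jv)$, so
\[ \nabla^2_{v,v}u+\nabla^2_{Jv,Jv}u=-u+O\bigl(|\nabla\DB u|+k^{-1/2}\bigr)\]
at this point. Consequently
\[ \mathrm{Hess}\,\rho\,(v,v)+\mathrm{Hess}\,\rho\,(Jv,Jv)=-2|u|^2+O\bigl(k^{-1/2}|u|+k^{-1}\bigr)<0 .\]
A subspace on which the leafwise Hessian is non-negative thus meets its image under $J$ trivially. So the leafwise Hessian has at least $m$ negative eigenvalues.

Fix $k$, and fix $c_0>0$ so small that $\{\rho\leq c_0\}$ is a leafwise tubular neighbourhood of~$X$. Perturb $\rho$ slightly outside this set to a generic function. The bound on
the index persists. So $\widehat X$ is obtained from the tubular neighbourhood by attaching handles of index at least~$m$.

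\vspace{1mm}

(iii) {\em Minimality.} For each leaf $\LL$ of $\widehat X$ the set $\LL\cap X$ is dense in~$X$. It remains to show that it is connected; here we argue as in~\cite{mpp18}.

By genericity, the leafwise critical points of $\rho$ outside $X$ form a compact curve that meets each plaque in finitely many points. Consider a trajectory of the negative
leafwise gradient that never enters $\{\rho<c_0\}$. The gradient tends to zero along it, so it eventually stays in an arbitrarily small neighbourhood of that curve. It then
stays in one plaque and converges to a critical point. The points of $\LL$ with such trajectories lie in countably many centre-stable manifolds, each of codimension at least $m\geq2$.
A generic path in $\LL$ between two points of $X$ avoids them. The flow carries this path into $\{\rho<c_0\}$ in finite time, and from there it retracts into $\LL\cap X$.
\end{proof}

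\begin{proof}[Proof of Proposition~\ref{prop:ambient}]
Let $m=n+2$ and $X_0=\partial(W\times D^4)$. This is an almost contact manifold. The inclusion $W\times\{*\}\subset X_0$ induces isomorphisms on $\pi_j$ for
$j\leq n+1$, and it is covered by a stable isomorphism of tangent bundles. Apply Propositions \ref{prop:concave} and~\ref{prop:closed}. The manifold $W$ has the homotopy type of
a complex of dimension $n+1$. So its inclusion is homotopic first to a map into $A_0\subset\widehat X$, and then, since $(\widehat X,X)$ is $(n+1)$-connected, to a map $f$ into~$X$. The
inclusion $X\subset\widehat X$ induces isomorphisms on $\pi_j$ for $j\leq n$ and has trivial normal bundle. Hence $f$ has the required properties.
\end{proof}

\section{Milnor fibres in the leaves}
\label{section:Milnor}

For the rest of the paper, $X$ is as in Proposition~\ref{prop:surgery}. By Proposition~\ref{prop:transverse} there is an asymptotically holomorphic $s$ with
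$|s|+|\partial s|\geq\eta$ on~$X$. Let $Z=s^{-1}(0)$. Property (1) of Proposition~\ref{prop:surgery} then holds. Write $B(p,R)$ for the ball of radius $R$ about $p$ in its leaf of~$X$. For fixed
$R$ and large $k$ it is a disc in a plaque.

Call a polynomial $q$ on $\C^{n+1}$ {\bf generic} if it has degree $d\geq4$, its leading form has an isolated singularity, and its critical points are non-degenerate with distinct non-zero
values. For $\varrho$ large, $F_q=q^{-1}(0)\cap\{|z|\leq\varrho\}$ is a copy of the Milnor fibre of $z_0^d+\cdots+z_n^d$. In particular it is $(n-1)$-connected. Since $|dq|$ is bounded below at
infinity, symplectic parallel transport between the fibres of $q$ is complete. So, for $\varrho$ large, $F_q$ contains Lagrangian vanishing cycles forming a distinguished basis of~$H_n(F_q)$. Each bounds a thimble in $\C^{n+1}$, so its framed class
is the one induced from~$\C^{n+1}$.

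\begin{defn}
A {\bf Milnor fibre} in $B(p,R)$ is the image $F\subset Z\cap B(p,R)$ of a symplectic embedding of some $F_q$, such that the framed class of each vanishing cycle is the one given by
contracting it in $B(p,R)$.
\end{defn}

\begin{lem}
\label{lem:Milnor}
For every $R$ there is $R'>R$ such that, for all large $k$ and all $p\in X$, the set $Z\cap B(p,R)$ is contained in a Milnor fibre in $B(p,R')$.
\end{lem}

\begin{proof}
Otherwise there are sequences $k_l\ra\infty$ and $p_l$ for which the assertion fails with $R'=l$. In rescaled Darboux charts about $p_l$, and after a gauge transformation, the functions $s$ become functions
$\sigma_l$ on larger and larger balls in $\C^{n+1}$, with the connection $d-i\lambda_0$. A subsequence converges in $C^1_{\mathrm{loc}}$ to
\[ \sigma=fe^{-|z|^2/4},\quad\text{where $f$ is entire and }|\sigma|+|\nabla\sigma|\geq\eta.\]
Write $B_r$ for the Euclidean ball of radius $r$. After increasing $R$ slightly, we may replace $B(p_l,R)$ by~$B_R$.

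We shall use symplectic parallel transport for a family $h_t$ of functions with smooth symplectic zero sets. This is the flow of the vector field $V_t$ that is symplectically orthogonal to
the zero set and satisfies $dh_t(V_t)=-\partial_th_t$. Where defined, it maps zero sets to zero sets symplectically.

Choose a generic polynomial $q$ very close to $f$ on $B_{R+3}$. Choose $\varrho>R+3$ as above, and then $T$ so large that $q+f/T$ is very close to $q$ on $B_{\varrho+2}$. Consider the
functions $f+cq$ for $|c|\leq T+1$. The section $qe^{-|z|^2/4}$ and its covariant derivative tend to zero at infinity. So there is a fixed ball outside which all the sections $(f+cq)e^{-|z|^2/4}$
are uniformly transverse to zero. It follows that the analytic set
\[ \{(z,c)\co f(z)+cq(z)=0,\;d(f+cq)_z=0\}\]
is proper over the $c$-plane. Its image is analytic and misses $c=0$, so it is discrete. Choose a path $c(t)$ from $0$ to $T$ that avoids this image and is $C^1$-close to the straight one.

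Now join the zero set of $\sigma_l$ to that of $q$ in three stages:
\begin{itemize}
\item[(a)] the linear path from $\sigma_l$ to~$\sigma$;
\item[(b)] the path $f+c(t)q$ from $f$ to $f+Tq$;
\item[(c)] the linear path from $q+f/T$ to~$q$.
\end{itemize}
We transport $F_q$ backwards through these stages. In (c) it moves very little. In (b) the transport field is bounded on the whole zero set, so $F_q$ stays in a ball that does not depend on~$l$. On a slightly
larger ball the zero sets in (a) are symplectic and the transport field is small, once $l$ is large. We obtain a symplectic embedding $\Phi\co F_q\ra\sigma_l^{-1}(0)$ with image in a fixed ball. It is isotopic to the
inclusion through normally framed embeddings, so its image is a Milnor fibre.

Finally, transport a point of $\sigma_l^{-1}(0)\cap B_R$ forwards. In (a) and (c) it moves very little. The zero sets in (b) are those of
\[ f+\kappa(q-f),\qquad\kappa=c/(1+c),\]
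and the total variation of $\kappa$ along the path is at most~$2$. As $q-f$ is very small on $B_{R+2}$, the point moves very little in (b) as well. It therefore arrives in $q^{-1}(0)\cap B_{R+1}\subset F_q$, and so it lies in the
image of~$\Phi$. This contradicts the choice of $(k_l,p_l)$ for $l$ large.
\end{proof}

Set $R_0=0$ and $R_{j+1}=(R_j+4)'$. We now fix $k$ so large that the lemma applies to the radii $R_j+4$ for $j\leq n+2$. A Milnor fibre in $B(p,R_j)$ that contains
$Z\cap B(p,R_{j-1}+4)$ is said to be of {\bf level}~$j$. These exist at every point $p$, for $1\leq j\leq n+3$. By Moser's argument, a Milnor fibre $F$ has parallel copies $F\times\{t\}$ in all
sufficiently close leaves.

\begin{lem}
\label{lem:generate}
The pair $(X,Z)$ is $n$-connected. The image of $\partial$ is generated by the framed classes of vanishing cycles in Milnor fibres of level $n+2$.
\end{lem}

\begin{proof}
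Let $N_j(p)$ be a transverse thickening of $B(p,R_j+1)$ of width $\delta_j$, where $\delta_0\ll\delta_1\ll\cdots$ are all small. In such thin flow boxes $Z$ is a product, up to a small leafwise isotopy. Hence the inclusion
of the union of the pairs $(N_j(q),Z\cap N_j(q))$, over all $q$ sufficiently close to $p$, into $(N_{j+1}(p),Z\cap N_{j+1}(p))$ factors up to homotopy through
\[ (B(p,R_{j+1}),F),\]
with $F$ of level $j+1$. This last pair is $n$-connected.

Let $h\co(D^l,S^{l-1})\ra(X,Z)$ be a map with $l\leq n+1$. Triangulate $D^l$ very finely, and choose a point $p_\Delta\in h(\Delta)$ for each simplex~$\Delta$. By induction on $j\leq n$ we can deform $h$, relative to $S^{l-1}$, so that
each $j$-simplex $\Delta$ is mapped into $Z$, by a homotopy that keeps $\Delta$ inside $N_{j+1}(p_\Delta)$. This proves the first claim. In particular $Z$ is simply connected.

For $l=n+1$, the class of $h$ is now the sum of the classes of the top simplices. Each of these comes from a group $\pi_{n+1}(B(p,R_{n+2}),F)\cong H_n(F)$, which is generated by the vanishing cycles.
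\end{proof}

\section{Lagrangian links}
\label{section:links}

It remains to prove part (3) of Proposition~\ref{prop:surgery}.

\subsection{Vanishing lattices}
A {\bf vanishing lattice} $(H,\Delta)$ consists of a finitely generated free abelian group $H$ with a $(-1)^n$-symmetric form, and a generating set $\Delta$. This set is required to be a single orbit of the group generated by the
Picard--Lefschetz transformations in its elements, and to contain two elements with product~$1$. For $n$ even its elements have square $2\epsilon$, where $\epsilon=(-1)^{n/2}$. For $n$ odd, all our examples have a basis in $\Delta$. They
therefore carry a quadratic refinement $Q\co H\ra\Z/2$ of the form with $Q=1$ on~$\Delta$.

The vanishing cycles of a Milnor fibre $F$ define a vanishing lattice $(H_n(F),\Delta(F))$. We use the following theorem of Ebeling~\cite{ebel84} for $n$ even and Janssen~\cite{jans83} for $n$ odd. Their hypotheses ask for a sublattice of type $U_{12}$
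or $E_6$, respectively, and these are present in degree $d\geq4$; see also~\cite{beau86}.

\begin{thm}
\label{thm:lattice}
Let $(H,\Delta)$ be a vanishing lattice as above that contains the one of $z_0^d+\cdots+z_n^d$, where $d\geq4$ and $n\geq2$. Then $x\in H$ lies in $\Delta$ if and only if $x\cdot H=\Z$, and $x\cdot x=2\epsilon$ for $n$ even,
or $Q(x)=1$ for $n$ odd.
\end{thm}

For $n$ even $H_n(F)$ contains a hyperbolic plane, so every even integer is the square of one of its elements.

Let $\VV(F)$ be the set of Lagrangian spheres obtained from the vanishing cycles of $F$ by Dehn twists along vanishing cycles. These spheres represent all of $\Delta(F)$. By~\eqref{eqn:PL}, their framed classes are induced from the ambient ball. Call two
Lagrangian spheres in the same leaf {\bf adjacent} if their intersection number is~$\pm1$.

\begin{lem}
\label{lem:chain}
Let $F$ and $F'$ be Milnor fibres of level $n+2$, or nearby parallel copies of such, in the same leaf of~$X$. Then any spheres in $\VV(F)$ and $\VV(F')$ are joined by a chain of successively adjacent Lagrangian spheres in~$Z$.
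\end{lem}

\begin{proof}
For a single Milnor fibre $F$, Pham's distinguished basis~\cite{pham65} is connected under adjacency. Its component in $\Delta(F)$ is preserved by the Picard--Lefschetz transformation in each basis element, because that transformation fixes
the element up to sign. So $\VV(F)$ is connected.

Next suppose that $F_1\subset F_2$ are Milnor fibres. Choose adjacent $a,b\in\VV(F_1)$. For $n$ even, their classes lie in $\Delta(F_2)$ by Theorem~\ref{thm:lattice}. For $n$ odd, the refinement $Q$ of $F_2$ takes the value $1$ on at least one of $a$, $b$ and $a+b$, and that
class lies in $\Delta(F_2)$. In either case some sphere in $\VV(F_2)$ is adjacent to $a$ or to~$b$.

Finally, join the centres of $F$ and $F'$ by a sequence of points in their leaf of $X$, with consecutive distances at most~$1$. Choose Milnor fibres of level $n+2$ at the intermediate points. Any two consecutive ones lie in a common Milnor fibre of level $n+3$.
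\end{proof}

\subsection{Local links}
We recall a fact about embeddings. In a simply connected manifold of dimension $2n+1\geq5$, any homotopy between two embeddings of $S^n$ can be deformed, relative to its ends, to an isotopy~\cite{haef61}. So homotopic links differ by finitely many crossing changes between distinct
components. Each crossing change is a band sum with a small Hopf link, whose position is irrelevant.

A {\bf piece} is a pair $(F,x)$, where $F$ is a Milnor fibre of level $n+2$, or a parallel copy, and $x\in H_n(F)$. It determines an embedded sphere in a thin neighbourhood of $F$, up to isotopy, and a framed class induced from the ambient ball. A framed link is {\bf local} if there
are finitely many pieces with disjoint Milnor fibres, distributed among the components, such that each component is a band sum of its pieces and its framing agrees stably with that of the band sum.

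Consider parallel pieces $(F\times\{t_j\},x_j)$ with $\sum x_j=0$, in a flow box $F\times I$. We may choose the box disjoint from any given finite set of pieces, and move the bands off it by general position. The band sum of these parallel pieces is null-homotopic in the box, with
trivial framed class. Adding them to a component therefore does not change the isotopy class of the link. We call this an {\bf insertion}.

\begin{lem}
\label{lem:local}
A framed link whose framed classes lie in the image of $\partial$ is isotopic to a local link in which every component has at least one piece, and all pieces $(F,x)$ have $x\in\Delta(F)$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:generate}, each component is homotopic, compatibly with stable framings, to a band sum of vanishing cycles. Passing to parallel copies makes their Milnor fibres disjoint. So it suffices to express a small Hopf link by pieces.

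Take adjacent $a,b\in\VV(F)$ and levels $t_1<t_2<t_3<t_4$ in a new flow box. Let $h_1$ be the band sum of $a\times\{t_1\}$ and $-a\times\{t_3\}$, and $h_2$ that of $b\times\{t_2\}$ and $-b\times\{t_4\}$. Both are null-homotopic in the simply connected box, so $h_1$ bounds an embedded disc.
The sphere $h_2$ has intersection number $\pm a\cdot b$ with this disc, so in the complement of $h_1$ it is homotopic to a meridian. Hence $h_1\cup h_2$ is a small Hopf link, and both signs occur. An insertion gives pieces to any component that has none.
\end{proof}

For $n$ odd we need an integer to detect the framing. Let $\Lambda$ be a framed sphere, homologous to a cycle $x$ supported in finitely many leaves, inside an open set $N$ with $H_{n+1}(N)=0$. Let $\Lambda'$ be its push-off along the first framing vector, and $x^+$ a small transverse
push-off of~$x$. Define $w(\Lambda)$ as the intersection number in $N\times[0,1]$ of a homology from $\Lambda$ to $x$ with a homology from $\Lambda'$ to~$x^+$.

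This number is independent of the homologies. It is unchanged by isotopies of $\Lambda$ in $N$, and by enlarging $N$ to a set of the same kind. Changing the framing by a generator of the kernel of $\pi_n(\SO(n+1))\ra\pi_n(\SO)$ changes $w$ by~$\pm2$. If $\Lambda$ is a Lagrangian sphere homologous to $x$
inside a leaf, then its two Dehn framings have $w=1$ and $w=-1$. For a component of a local link we take $x$ to be the sum of its pieces.

\begin{lem}
\label{lem:normalise}
By insertions we can achieve the following for each component, with pieces $(F_\nu,x_\nu)$. For $n$ even, $\sum x_\nu\cdot x_\nu=2\epsilon$. For $n$ odd, $w=1$ and $\sum Q(x_\nu)=1$.
\end{lem}

\begin{proof}
Take $a,b\in\Delta(F)$ with $a\cdot b=\pm1$, where for $n$ even the sign is chosen so that $a+b\in\Delta(F)$. Inserting the three pieces $a$, $b$, $-a-b$ changes the parity of the number $l$ of pieces.

For $n$ even we make $l$ odd in this way, so that the sum of the squares is $2\epsilon l$. Then we insert $y$ and $-y$, where $y\cdot y=\epsilon(1-l)$.

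For $n$ odd, the band sum of Dehn framings has $w\equiv l\pmod2$. The same is then true for the given framing, which is stably equal to it. The cycle
\[ r=a\times\{t_1\}+b\times\{t_2\}-(a+b)\times\{t_3\}\]
bounds, up to sign, the chain $a\times[t_1,t_2]+(a+b)\times[t_2,t_3]$. So its linking number with $r^+$ is $a\cdot b$, up to a universal sign. Inserting $r$ changes $w$ by this amount, and we can choose either sign. Repeat until $w=1$. Then $l$ is odd, and $\sum Q(x_\nu)=l=1$ in~$\Z/2$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Proposition~\ref{prop:surgery}]
Parts (1) and (2) were established in Section~\ref{section:Milnor}. For (3), let $\Lambda_1,\ldots,\Lambda_l$ be a local link as provided by Lemmas \ref{lem:local} and~\ref{lem:normalise}. Choose distinct leaves $\LL_1,\ldots,\LL_l$ of~$X$. They are dense, so a small
transverse shift puts all pieces of $\Lambda_i$ into $Z\cap\LL_i$.

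By Lemma~\ref{lem:chain} there is a finite set $\CC_i$ of Lagrangian spheres in $Z\cap\LL_i$ that is connected under adjacency and contains a distinguished basis for the Milnor fibre of each piece of~$\Lambda_i$. We may assume that these spheres are in general position. To their union add the
arcs along which the band sums in $\Lambda_i$ are formed, and further arcs and $2$-discs that make it simply connected. By general position we obtain pairwise disjoint complexes of dimension $n$ in~$Z$. Let $N_i$ be disjoint regular neighbourhoods of them. They are simply connected and
satisfy $H_{n+1}(N_i)=0$. We may take the spheres of the pieces close to the distinguished bases, so that $\Lambda_i\subset N_i$.

Let $H_i$ be the free abelian group on $\CC_i$, with the intersection form. Let $\Delta_i$ be the orbit of $\CC_i$ under the group generated by the Picard--Lefschetz transformations in the elements of~$\CC_i$. Since $\CC_i$ is connected, $(H_i,\Delta_i)$ is a vanishing lattice. It contains those of the pieces.

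Let $x_i\in H_i$ be the sum of the pieces of~$\Lambda_i$. At least one piece $(F,x)$ has $x\in\Delta(F)$, so some class in $H_n(F)$ has product $1$ with~$x$. The other pieces are disjoint from $F$, and hence $x_i\cdot H_i=\Z$. By Lemma~\ref{lem:normalise} and Theorem~\ref{thm:lattice} we have
$x_i\in\Delta_i$.

Thus a product of Dehn twists along spheres of $\CC_i$, supported in $N_i$, carries a sphere of $\CC_i$ to an embedded Lagrangian sphere $L_i\subset N_i$ that represents~$x_i$. By~\eqref{eqn:PL}, $L_i$ and $\Lambda_i$ have the same framed class in~$\Pi(N_i)$. So $\Lambda_i$ is isotopic to $L_i$ inside
$N_i$, and the framing carried along by the isotopy is stably equal to the Dehn framings. For $n$ even, every such framing is a Dehn framing. For $n$ odd it has $w=1$, so again it is a Dehn framing. The $N_i$ are disjoint, so these isotopies combine to an isotopy of the link.
\end{proof}

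\end{document}
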